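\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\bC{\mathbf{C}}
\def\cL{\mathcal{L}}
\def\cS{\mathcal{S}}
\def\cM{\mathcal{M}}
\def\cH{\mathcal{H}}
\def\sB{\mathsf{B}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Logarithmic convergence to the tangent cone]{Area-minimizing hypersurfaces with logarithmic convergence to the tangent cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct area-minimizing hypersurfaces in $\R^9$ with an isolated singular point at which the tangent cone is approached only at a logarithmic rate. The cone is the cylinder over either of the two minimizing quadratic cones in $\R^8$. For these cylinders, we also show that every minimizer converges either at a power rate or according to the same logarithmic law.
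\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

An \textit{area-minimizing hypersurface} is the boundary of a set $E\subset\R^d$ that minimizes perimeter among its compactly supported perturbations. We call such a set a \textit{minimizer}. If $0\in\partial E$, then the rescalings
$$E_\rho:=\rho^{-1}E$$
converge to minimizing cones along subsequences of $\rho\to0$. The boundary of such a limit is a \textit{tangent cone}. Once the tangent cone is known to be unique, the next question is how fast it is approached.

For cones that are smooth away from the vertex, Allard--Almgren \cite{AA} proved convergence at a power rate under an integrability assumption. Simon \cite{S1} removed the assumption, at the cost of a logarithmic rate. Adams--Simon \cite{AS} then produced minimal submanifolds that do converge logarithmically, starting from a non-integrable cone that satisfies a sign condition. To our knowledge, no minimizing hypercone with an isolated singularity is known to be non-integrable, and it has remained open whether an area-minimizing hypersurface in Euclidean space can converge to its tangent cone more slowly than every power of $\rho$.

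The simplest cones with a larger singular set are cylinders over the quadratic cones
$$C_{p,q}=\{(x',x'')\in\R^{p+1}\times\R^{q+1}: q|x'|^2=p|x''|^2\}.$$
For $p+q\ge7$, Simon \cite{S2} proved uniqueness of these cylindrical tangent cones, with a power rate. Sz\'ekelyhidi \cite{Sz2} constructed minimizers with an isolated singularity and a cylindrical tangent cone, again with a power rate. See Halavati--Spolaor \cite{HaSp} for recent work on minimizers near such cones.

The case $p+q=6$ is different. It contains the only known singular minimizing cones in $\R^8$, namely the Simons cone $C_{3,3}$ and the cone $C_{2,4}$. Writing points of $\R^9$ as $X=(x,y)\in\R^8\times\R$, with $r=|x|$, the cylinder
$$\bC:=C_{p,q}\times\R,\qquad (p,q)=(3,3)\text{ or }(2,4),$$
carries the $1$-homogeneous Jacobi field
$$\phi=y^3r^{-2}-y,$$
which is not integrable. Uniqueness of $\bC$ as a tangent cone was proved by Sz\'ekelyhidi \cite{Sz1} for $C_{3,3}$, and by Firester--Tsiamis--Wang \cite{FTW} for $C_{2,4}$. The proof in \cite{Sz1} finds an obstruction of order $\delta^{4/3}$ to integrating $\delta\phi$, and builds minimal surfaces modeled on $\delta\phi$ in long but finite annuli.

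In this paper, we show that this slow behavior can persist all the way to the singular point.

To state the result, recall that each side of $C_{p,q}$ is foliated by the dilations of a smooth minimizing hypersurface $H_\pm$, see \cite{BDG,HS}. Far from the origin, $H_\pm$ is the normal graph over the cone of
\begin{equation}\label{Leaves}
\pm\big(r^{-2}+b_\pm r^{-3}+O(r^{-5})\big),\qquad\text{where } b_++b_-<0
\end{equation}
by \cite{Sz1,FTW}. Set $H_0=C_{p,q}$ and $H_a=|a|^{1/3}H_{\sign a}$, and define $\Lambda:\R^8\to\R$ by
$$\Lambda=a\quad\text{on } H_a.$$
Then $|\Lambda|$ is comparable to $r^2\dist(\cdot,C_{p,q})$. Define also
\begin{equation}\label{Constants}
\beta=-\frac4\pi(b_++b_-)>0,\qquad A=\frac3\beta,
\end{equation}
and the density excess
$$W(\rho)=\cH^8(\partial E_\rho\cap B_1)-\cH^8(\bC\cap B_1).$$

\begin{thm}\label{MainExistence}
Let $(p,q)=(3,3)$ or $(2,4)$. There is a minimizer $E$ in $B_1\subset\R^9$ such that $\partial E$ is smooth away from $0$, has tangent cone $\bC$ at $0$, and satisfies
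\begin{equation}\label{LogLaw}
\Lambda(x)=\Big(\frac{A}{|\log\rho|}\Big)^3\big(y^3-yr^2+o(1)\big)\quad\text{as }\rho\to0,
\end{equation}
uniformly on $\partial E_\rho\cap B_1$. Moreover, for small $\rho$ we have
\begin{equation}\label{Slow}
\dist_{\mathrm{Haus}}(\partial E_\rho\cap B_1,\bC\cap B_1)\sim|\log\rho|^{-1}\quad\text{and}\quad W(\rho)\ge c|\log\rho|^{-7}.
\end{equation}
\end{thm}

Here $\sim$ means that the ratio is bounded above and below by positive constants.

\begin{rem}
Away from the axis $\{x=0\}$, \eqref{LogLaw} says that $\partial E_\rho$ is the graph of $(A/|\log\rho|)^3(\phi+o(1))$. The bound on $W$ rules out any epiperimetric inequality at $\bC$ that would give a power decay of the density excess. Products with $\R^{d-9}$ give logarithmically converging minimizers in every dimension $d\ge9$. An example in $\R^8$ would require a new minimizing cone.
\end{rem}

The law \eqref{LogLaw} is the only alternative to a power rate. No symmetry is assumed here:

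\begin{thm}\label{MainRates}
There is a constant $\alpha>0$ with the following property. Suppose that $E$ is a minimizer near $0\in\R^9$, with tangent cone $\bC$ at $0$. Then

a) either $|\Lambda|=O(\rho^\alpha)$ on $\partial E_\rho\cap B_1$ as $\rho\to0$;

b) or, after possibly changing $y$ to $-y$, there are rotations $R_\rho=I+O(|\log\rho|^{-2})$ such that \eqref{LogLaw} holds uniformly on $\partial(R_\rho E_\rho)\cap B_1$.

In case b), the origin is an isolated singular point and \eqref{Slow} holds.
\end{thm}

Our approach comes from the work of Savin--Yu \cite{SY} on contact points with integer frequencies in the thin obstacle problem. There, a homogeneous solution of the linearized problem may violate the constraints, and it is replaced by a function corrected in a boundary layer. The defect of the replacement has a non-trivial projection onto the homogeneous solutions, which forces a logarithmic drift. Compactness then gives a dichotomy at each scale, and its iteration bounds the rate of convergence from above.

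Here the field $\delta\phi$ is not a small graph when $r\lesssim\delta^{1/3}$. We replace it by the hypersurface $\{\Lambda=\delta r^2\phi\}$, which follows the leaves $H_a$ in this boundary layer. The defect has size $\delta^{4/3}$. We compute its projection exactly (Lemma \ref{Drift}), and use the drift to bound the rate from below as well.

To a minimizer $E$ close to the cone we attach numbers $a_0,a_1,a_2,a_3$. They are the coefficients of the $O(p+1)\times O(q+1)$-invariant Jacobi fields of degrees $-2,-1,0,1$, the last of which is $\phi$. We set $\xi=(a_0,a_1,a_2)/a_3$. We say that $E$ is \textit{well-approximated} if it is invariant and these four modes describe it up to an error $\theta a_3$. We write $E\in\cS$ if in addition $|\xi(E)|\le\theta$, see Definition \ref{DefWell}. The construction rests on the following lemma.

\begin{lem}\label{Dichotomy}
There are positive constants $\rho_0$, $\theta$, $c$ and $C$ such that, for each $\eps>0$, the following holds when $\tilde\delta$ is small enough.

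If $E\in\cS$ and $\delta=a_3(E)\le\tilde\delta$, then $E'=E_{\rho_0}$ is well-approximated, and
$$c\delta^{4/3}\le\delta-a_3(E')\le C\delta^{4/3},\qquad|\xi(E')-D\xi(E)|\le\eps,$$
where $D=\operatorname{diag}(\rho_0^{-3},\rho_0^{-2},\rho_0^{-1})$. In particular,

a) either $E'\in\cS$;

b) or $|\xi(E')|>\theta$.
\end{lem}

If a) occurs at every step, then $a_3$ decays like $|\log\rho|^{-3}$. To exclude b), we adjust three parameters in the boundary data by a topological argument, as in the constructions of parabolic singularities by Vel\'azquez \cite{V} and Merle--Zaag \cite{MZ}. The difficulty is that minimizers with given boundary need not be unique, so they need not depend continuously on the parameters. We overcome this by showing that two minimizers with the same boundary have almost the same $\xi$ at every scale until b) occurs, however small that scale is (Proposition \ref{AlmostUnique}).

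The use of the foliation to measure distances, and of barriers to prevent concentration on the axis, is due to Sz\'ekelyhidi \cite{Sz1,Sz2} and Edelen--Sz\'ekelyhidi \cite{ES}. We give a short proof of the version that we need.

Section 2 contains background material and the analysis of the boundary layer. Section 3 computes the drift and proves Lemma \ref{Dichotomy}. Section 4 compares minimizers with the same boundary. The two theorems are proved in Section 5.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}

Constants depending only on $(p,q)$ are called \textit{universal}. A set or a function is \textit{invariant} if it is preserved by $G=O(p+1)\times O(q+1)$. We represent a minimizer by an open set whose boundary is the support of the perimeter measure. We use freely the compactness theorem, the density estimates and De Giorgi's $\eps$-regularity theorem for minimizers, see \cite{M}.

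Let $\sigma$ be the signed distance to $\bC$, positive on the side of $H_+$, and let $\nu=\nabla\sigma$. The link of $C_{p,q}$ is denoted by $\Sigma$.

\subsection{The foliation and Jacobi fields}
The hypersurfaces $H_\pm$ are smooth, invariant, and transversal to the rays from the origin \cite{HS}. The expansion \eqref{Leaves}, with the sign of $b_++b_-$, is \cite[Proposition 3.3]{Sz1} for $C_{3,3}$ and \cite[Proposition 1]{FTW} for $C_{2,4}$. The remainder can be differentiated, by elliptic estimates. Thus for $r\ge C|a|^{1/3}$, the leaf $H_a$ is the graph of
\begin{equation}\label{LeafGraph}
k_a=ar^{-2}+b(a)r^{-3}+O(a^2r^{-5}),\qquad b(a):=b_{\sign a}|a|^{1/3}a.
\end{equation}
It follows that $\Lambda$ is $3$-homogeneous and locally Lipschitz, with
\begin{equation}\label{LambdaBounds}
|\nabla\Lambda|\le Cr^2,\qquad|\Lambda|\sim r^2|\sigma|,\qquad\Lambda=r^2\sigma\big(1+O(|\sigma/r|^{1/3})\big).
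\end{equation}
The foliation gives a calibration, so each set $\{\Lambda<a\}$ is a minimizer in $\R^9$. For $a\ne0$, dilations generate a positive Jacobi field on $H_a$ which is comparable to $r^{-2}$.

The Jacobi operator of $\bC$ is $\cL=\Delta_{\bC}+6r^{-2}$. A Jacobi field $u$ is \textit{admissible} if $r^2u$ is locally bounded, also near the axis. The following facts can be found in \cite[Appendix 1]{S2}, \cite[Section 2]{ES}, \cite[Lemmas 2.2 and 2.4]{Sz1} and \cite[Section 2]{FTW}.

\begin{lem}\label{Jacobi}
Let $u$ be an admissible Jacobi field on $\bC\cap B_1$.

1) $u$ is a sum of homogeneous admissible Jacobi fields, orthogonal in $L^2(\bC\cap B_\rho)$ for each $\rho<1$. The possible degrees form a discrete set. The lowest is $-2$, and it is attained only by multiples of $r^{-2}$.

2) $\sup_{\bC\cap B_{1/2}}r^2|u|\le C\|u\|_{L^2(\bC\cap B_1)}$.

3) If $u$ is $1$-homogeneous, then $u=c\phi+\nu\cdot\sB X$ for some $c\in\R$ and some skew-symmetric matrix $\sB$.
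\end{lem}

Applying 1) and 2) at each point of the axis, we see that $r^2u$ extends continuously to the axis.

If $u$ is invariant, then $w=r^2u$ solves $w_{rr}+\frac2rw_r+w_{yy}=0$. Thus $w$ is an axially symmetric harmonic function on a domain in $\R^3\times\R$, and the axis is removable. The homogeneous ones are the multiples of
\begin{equation}\label{Defh}
h_m=\frac12\int_{-1}^1(y+itr)^m\,dt=\frac{\operatorname{Im}(y+ir)^{m+1}}{(m+1)r},\qquad m=0,1,2,\dots
\end{equation}
Note that $|h_m|\le|X|^m$, $h_m(0,y)=y^m$ and $h_3=r^2\phi$. Functions of $(r,y)$ will also be viewed as functions on $\R^9$.

\subsection{The boundary layer}

\begin{defi}
For a continuous function $f$, its \textit{replacement} is the set
$$E[f]=\{(x,y):\Lambda(x)<f(x,y)\}.$$
The distance from a set $E$ to this replacement in $U\subset\R^9$ is
$$d_U(E,f)=\inf\{\eps>0:\ E[f-\eps]\cap U\subset E\cap U\subset E[f+\eps]\}.$$
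\end{defi}

We have $|\Lambda-f|\le d_U(E,f)$ on $\partial E\cap U$ when $U$ is open, and
$$d_{B_1}(E_\rho,\rho^{-3}f(\rho\,\cdot))=\rho^{-3}d_{B_\rho}(E,f).$$

Outside a layer of width $\delta^{1/3}$ around the axis, a minimizer that is $\delta$-close to the cone is a graph:

\begin{lem}\label{Graph}
Let $E$ be a minimizer in an open set $U$, with $d_U(E,0)\le\delta$, and let $K\subset U$ be compact. If $\delta$ is small, then in $K\cap\{r\ge R_0\delta^{1/3}\}$ the set $E$ is the normal subgraph of a smooth function $u$ on $\bC$, with
$$\sum_{i=0}^3r^i|\nabla^iu|\le C\delta r^{-2},\qquad|\cL u|\le C\delta^2r^{-7}.$$
Here $R_0$ is universal, and $C$ depends on $K$ and $U$.
\end{lem}

\begin{proof}
After a dilation by $1/r$, the boundary $\partial E$ lies within distance $C\delta r^{-3}\le CR_0^{-3}$ of a smooth piece of $\bC$, and it separates the two sides. De Giorgi's theorem and Schauder estimates give the first bound. The second holds because the mean curvature of the graph differs from $\cL u$ by quadratic terms.
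\end{proof}

Inside the layer we use barriers. As in \cite{Sz2}, an odd power makes the barrier smooth where it crosses the cone.

\begin{lem}\label{Barrier}
Given $N\ge1$, there is a constant $K_0$ such that the following holds for small $\delta$. Let $\|\psi\|_{C^2(\R)}\le N$ and $\Omega=\{\Lambda\ge\delta\psi(y)^3\}$. If $E$ is a minimizer near a point $P$, then the restriction of $\dist(\cdot,\Omega)$ to $\overline E$ cannot have a local minimum at $P$ with value $K_0\delta$.
\end{lem}

\begin{proof}
Let $Q=(x_0,y_0)\in\partial\Omega$ with $t=|x_0|>0$. We claim that $\partial\Omega$ is $C^2$ near $Q$, and that its principal curvatures at $Q$, taken positive where $\Omega$ is convex, satisfy
\begin{equation}\label{Curvatures}
\Big|\sum\kappa_i\Big|\le CN^3\delta t^{-2},\qquad\min\kappa_i\le-c/t.
\end{equation}
Put $\lambda=\delta^{1/3}$ and dilate by $1/t$ about $(0,y_0)$. Then $\partial\Omega$ becomes $\{x\in H_{\mu(y)^3}\}$, where $\mu(y)=\lambda\psi(y_0+ty)/t$. We have
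$$|\mu(0)|\le\min\{C,N\lambda/t\},\qquad|\mu'|\le N\lambda,\qquad|\mu''|\le N\lambda t.$$
For $\mu$ near $\mu(0)$, write $H_{\mu^3}$ near $x_0/t$ as the graph of $\Phi(\cdot,\mu)$ over the tangent plane to $H_{\mu(0)^3}$ at $x_0/t$. The function $\Phi$ is $C^2$, and at the base point
$$|\Phi_\mu|\le C\mu(0)^2,\qquad|\Phi_{\mu\mu}|\le C|\mu(0)|.$$
For small $|\mu(0)|$ this follows from \eqref{LeafGraph}, since $k_{\mu^3}=\mu^3r^{-2}+b_\pm|\mu|\mu^3r^{-3}+O(\mu^6)$. In the remaining range it follows by compactness.

Now $\partial\Omega$ is the graph of $\Phi(\cdot,\mu(y))$. At the base point, its gradient is $O(N\lambda)$ and points in the $y$-direction. Its Hessian in the other variables is the second fundamental form of the leaf, which is trace-free. So the mean curvature is at most
$$C|\Phi_{\mu\mu}(\mu')^2+\Phi_\mu\mu''|\le CN^3\lambda^3/t.$$
The second fundamental form of an invariant hypersurface in $\R^8$ has norm at least $1/r$, as one sees from the directions tangent to the orbits. Hence the leaf has principal curvatures of both signs and of definite size. Scaling back gives \eqref{Curvatures}.

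Suppose that there is a local minimum at $P$ with value $d=K_0\delta$. Let $Q$ be a point of $\Omega$ nearest to $P$, so that $B_d(P)$ misses $\Omega$. If $Q=(0,y_0)$, then $\psi(y_0)=0$, and $\Omega$ contains $Q+\{\Lambda\ge\delta N^3|y|^3\}$. This cone has interior points and is symmetric about $Q$, so it meets $B_d(P)$. Hence $Q$ is off the axis, \eqref{Curvatures} holds, and $\kappa_i\ge-1/d$.

It follows that $\dist(\cdot,\Omega)$ is $C^2$ near the midpoint of $P$ and $Q$. Its level set there has principal curvatures $\kappa_i/(1+d\kappa_i/2)$. Translate this level set by $(P-Q)/2$. By the triangle inequality, it then touches $\overline E$ from the outside at $P$. Thus $P$ is a regular point of $\partial E$, and comparison gives
$$0\le\sum\frac{\kappa_i}{1+d\kappa_i/2}=\sum\kappa_i-\frac d2\sum\frac{\kappa_i^2}{1+d\kappa_i/2}\le\big(CN^3-cK_0\big)\delta t^{-2}.$$
This is false if $K_0$ is large.
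\end{proof}

\begin{prop}\label{Compactness}
Let $\delta_n\to0$, and let $E_n$ be minimizers in an open set $U$ with $d_K(E_n,0)=O(\delta_n)$ for each compact $K\subset U$. Along a subsequence, the graph functions $u_n/\delta_n$ converge in $C^2$, locally away from the axis, to an admissible Jacobi field $u$. If $w$ is any continuous extension of $r^2u$ to $U$, then
$$d_K(E_n,\delta_nw)=o(\delta_n)\quad\text{for each compact }K\subset U.$$
\end{prop}

In this situation we write $(E_n,\delta_n)\to u$.

\begin{proof}
Lemma \ref{Graph} gives the convergence to $u$. With \eqref{LambdaBounds}, it also gives the last assertion when $K$ avoids the axis. It remains to show that, given $Y=(0,y_0)\in U$ and $\eps\in(0,1)$, there is a neighborhood of $Y$ in which
\begin{equation}\label{OneSide}
E_n\subset E[\delta_n(w(Y)+3\eps)]\quad\text{for large }n.
\end{equation}
The opposite inclusion is proved in the same way, using the complement of $E_n$.

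Choose $s>0$ such that $K=\{r\le s,\ |y-y_0|\le s\}$ lies in $U$, and $w\le w(Y)+\eps$ on $K$. Choose $C_1$ such that $|\Lambda|\le C_1\delta_n$ on $\partial E_n\cap K$ and $d_K(E_n,0)\le C_1\delta_n$. Take $\psi$ with bounded $C^2$ norm such that
$$\psi^3\ge w(Y)+2\eps\ \text{ with equality at }y_0,\qquad\psi^3\ge C_1+1\ \text{ for }|y-y_0|\ge s.$$
Take $T$ with $(\psi+T)^3\ge C_1+1$ everywhere, and set
$$\Omega_t=\{\Lambda\ge\delta_n(\psi+t)^3\},\qquad0\le t\le T.$$
Let $K_0$ be the constant of Lemma \ref{Barrier} for this family.

Now choose $s'\le s$ small, depending on $K_0$ and $\eps$, and let $K'=\{r\le s',\ |y-y_0|\le s\}$. Since $|\nabla\Lambda|\le Cr^2$, for large $n$ every point of $K'$ within distance $K_0\delta_n$ of $\Omega_t$ satisfies
$$\Lambda\ge\delta_n\big((\psi(y)+t)^3-\eps/2\big).$$
No point of $\overline{E_n}\cap\partial K'$ satisfies this inequality. On $\{r=s'\}$ this follows from the convergence of the graphs, and on $\{|y-y_0|=s\}$ from the choice of $C_1$. When $t=T$, no point of $\overline{E_n}\cap K'$ satisfies it.

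The distance from $\overline{E_n}\cap K'$ to $\Omega_t$ is continuous in $t$, because $\Lambda$ has no local extrema. It exceeds $K_0\delta_n$ at $t=T$, and by Lemma \ref{Barrier} it never equals $K_0\delta_n$. So $E_n\cap K'$ misses $\Omega_0$, which gives \eqref{OneSide}.
\end{proof}

This identifies the minimizers inside the layer:

\begin{lem}\label{Necks}
Suppose that $(E_n,\delta_n)\to u$ in $U$, and let $w=r^2u$. Let $Y_n\to Y\in U$ be points on the axis, and let $\ell_n\to0$ with $\delta_n/\ell_n^3\to\kappa\in[0,\infty)$. Then
$$\ell_n^{-1}(E_n-Y_n)\to E[a],\qquad a=\kappa\,w(Y).$$
The boundaries converge smoothly near each regular point of $H_a\times\R$.
\end{lem}

\begin{proof}
By Proposition \ref{Compactness}, $d_{B_R}(\ell_n^{-1}(E_n-Y_n),a)\to0$ for each $R$. Then apply De Giorgi's theorem.
\end{proof}

\subsection{Well-approximated minimizers}
Fix $\eta\in C_c^\infty((\frac14,\frac12))$ with $\int\eta=1$. For $m=0,1,2,3$ define
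$$g_m=c_m|X|^{-2m-3}\eta(|X|)\,r^{-2}h_m,\qquad a_m(E)=\int_{\R^9}\big(1_E-1_{E[0]}\big)g_m\,dX,$$
where $c_m$ is chosen so that $\int_{\bC}g_m\,r^{-2}h_m=1$. On the link of $\bC$ we have $(r,y)=(\sin\vartheta,\cos\vartheta)$, with measure $|\Sigma|\sin^6\vartheta\,d\vartheta$, and $\phi=\sin4\vartheta/(4\sin^3\vartheta)$. Hence
\begin{equation}\label{c3}
c_3|\Sigma|=32/\pi.
\end{equation}
By orthogonality, for an invariant admissible Jacobi field $u$, the number $\int_\bC g_mu$ is the coefficient of $h_m$ in the expansion of $r^2u$. Each $a_m$ is continuous under $L^1$ convergence of sets, since $g_m$ is integrable.

Let $E$ be a minimizer in $B_1$ with $d_{B_1}(E,0)\le\delta$, and fix $R\ge R_0$. Then
\begin{equation}\label{ModesAsGraphs}
a_m(E)=\int_{\bC\cap\{r>R\delta^{1/3}\}}g_mu+O(\delta^2|\log\delta|).
\end{equation}
Indeed, the layer $\{r\le2R\delta^{1/3}\}$ contributes $O(\delta^2)$, because $|g_m|\le Cr^{-2}$. Outside the layer we integrate along normal lines. The Jacobian is $1+O(|\sigma|/r)$ and $|\nabla g_m|\le Cr^{-3}$, so the error is at most $C\int u^2r^{-3}\le C\delta^2|\log\delta|$. In particular $|a_m(E)|\le C\delta$, and by dominated convergence
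\begin{equation}\label{ModesConverge}
a_m(E_n)/\delta_n\to\int_\bC g_mu\quad\text{if }(E_n,\delta_n)\to u\text{ in }B_1.
\end{equation}

\begin{defi}\label{DefWell}
An invariant minimizer $E$ in $B_1$ is \textit{well-approximated} if $a_3(E)>0$ and
$$d_{B_1}\Big(E,\sum_{m=0}^3a_m(E)h_m\Big)\le\theta a_3(E).$$
We then set $\xi(E)=(a_0(E),a_1(E),a_2(E))/a_3(E)$. We write $E\in\cS$ if moreover $|\xi(E)|\le\theta$. The universal constant $\theta$ is fixed in the next section.
\end{defi}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The dichotomy near the cylinder}

For the linearized equation, $a_3$ is the same at all scales. The boundary layer makes it drift, and the drift can be computed from the linearized limit alone.

Given $\rho\in(0,1)$, define $\chi$ by
$$s^9\chi'(s)=\int_0^s\big(\eta(t)-\rho^{-1}\eta(t/\rho)\big)\,dt,\qquad\chi(1/2)=0.$$
This function is constant near $0$ and vanishes for $s\ge1/2$. Two integrations by parts give
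\begin{equation}\label{ChiIntegral}
\int_0^\infty\chi s^7\,ds=\frac18\int_0^\infty\big(\eta(s)-\rho^{-1}\eta(s/\rho)\big)\log s\,ds=\frac18\log\frac1\rho.
\end{equation}

\begin{lem}\label{Drift}
Suppose that $(E_n,\delta_n)\to u$ in $B_1$, and let $w=r^2u$. Then
\begin{equation}\label{DriftLimit}
\frac{a_3(E_n)-a_3((E_n)_\rho)}{\delta_n^{4/3}}\to-\frac{32}\pi\int_\R\chi(|y|)\,y^3\,b(w(0,y))\,dy.
\end{equation}
If $w(0,y)=cy^3$, then this limit equals $\beta|c|^{1/3}c\log\frac1\rho$.
\end{lem}

\begin{proof}
Let $\lambda=\delta_n^{1/3}$ and $\Psi=\chi(|X|)\phi$. Since $\phi$ is a $1$-homogeneous Jacobi field on an $8$-dimensional cone, we have, with $s=|X|$,
$$\cL\Psi=s^{-9}(s^9\chi')'\phi=s^{-9}\big(\eta(s)-\rho^{-1}\eta(s/\rho)\big)\phi.$$
Fix a large $R$. By \eqref{ModesAsGraphs}, its rescaled version, and Green's formula,
\begin{align*}
\frac{a_3(E_n)-a_3((E_n)_\rho)}{c_3}&=\int_{\bC\cap\{r>R\lambda\}}u_n\cL\Psi+o(\lambda^4)\\
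&=\int_{\bC\cap\{r>R\lambda\}}\Psi\cL u_n+\int_{\bC\cap\{r=R\lambda\}}(\Psi\partial_ru_n-u_n\partial_r\Psi)+o(\lambda^4).
\end{align*}
By Lemma \ref{Graph}, the first integral in the last line is bounded by
$$C\lambda^6\int_{R\lambda}^1r^{-2}r^{-7}r^6\,dr\le C\lambda^4R^{-2},$$
with $C$ independent of $R$.

For the second, note that
$$\Psi=\chi(|y|)y^3r^{-2}+O(1),\qquad\partial_r\Psi=-2\chi(|y|)y^3r^{-3}+O(r^{-1}).$$
The remainders contribute $O(R^3\lambda^6)$. What is left is
$$\int_\R\int_\Sigma\chi(|y|)y^3\,\big[r^2\partial_r(r^2u_n)\big]_{r=R\lambda}\,d\omega\,dy.$$
By Lemma \ref{Necks} with $\ell_n=\lambda$, the function $\lambda^{-1}u_n(\lambda x,y)$ converges to $k_{w(0,y)}(|x|)$ near $|x|=R$, together with its $x$-derivatives, uniformly for $|y|\le1/2$. So \eqref{LeafGraph} gives
$$\big[r^2\partial_r(r^2u_n)\big]_{r=R\lambda}=\lambda^4\big(-b(w(0,y))+O(R^{-2})+o(1)\big).$$
Divide by $\lambda^4$, let $n\to\infty$ and then $R\to\infty$. With \eqref{c3}, this proves \eqref{DriftLimit}.

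If $w(0,y)=cy^3$, then each of the two leaves appears on one half of the axis. The integral in \eqref{DriftLimit} equals $|c|^{1/3}c\,(b_++b_-)\int_0^\infty\chi s^7ds$, and we conclude by \eqref{ChiIntegral} and \eqref{Constants}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Dichotomy}]
A harmonic function in the unit ball of $\R^4$ that is bounded by $1$ and vanishes to order $4$ at the origin is bounded by $C_2|X|^4$. Fix $\rho_0\le1/4$ with $C_2\rho_0\le1/2$. Then fix $\theta$ so small that
\begin{equation}\label{ThetaSmall}
3\theta<(\rho_0/2)^3,
\end{equation}
and that, for $\rho=\rho_0$, the right-hand side of \eqref{DriftLimit} lies strictly between
$$c:=\tfrac12\beta\log\tfrac1{\rho_0}\quad\text{and}\quad C:=2\beta\log\tfrac1{\rho_0}$$
whenever $|w(0,y)-y^3|\le3\theta$ for $|y|\le1/2$. This is possible since $b(\cdot)$ is continuous and $\beta>0$.

Suppose that the conclusion fails for some $\eps>0$, along a sequence $E_n\in\cS$ with $\delta_n=a_3(E_n)\to0$. By Proposition \ref{Compactness}, we may assume that $(E_n,\delta_n)\to r^{-2}w$, where $w=\sum\gamma_mh_m$ is invariant. By \eqref{ModesConverge}, we have $\gamma_3=1$ and $\xi(E_n)\to(\gamma_0,\gamma_1,\gamma_2)$. Let $P=\sum_{m\le3}\gamma_mh_m$. Since $E_n\in\cS$,
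\begin{equation}\label{LimitInS}
|w-P|\le\theta\quad\text{and}\quad|w-h_3|\le3\theta\quad\text{in }B_1.
\end{equation}
Lemma \ref{Drift} now gives the two bounds on $\delta_n-a_3(E_n')$ for large $n$.

The sets $E_n'$ have the limit $r^{-2}w'$ in $B_{1/\rho_0}$, where
$$w'=\rho_0^{-3}w(\rho_0\,\cdot)=\sum\rho_0^{m-3}\gamma_mh_m.$$
So $\xi(E_n')-D\xi(E_n)\to0$ by \eqref{ModesConverge}. Finally, the terms of $w'$ with $m\ge4$ add up to at most $C_2\theta\rho_0\le\theta/2$ in $B_1$. By Proposition \ref{Compactness}, $E_n'$ is well-approximated for large $n$. This is a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Minimizers with the same boundary}

From now on we fix
\begin{equation}\label{EpsChoice}
\eps_0=\rho_0^3\theta/3,
\end{equation}
and use Lemma \ref{Dichotomy} with $\eps=\eps_0$.

We solve the Plateau problem in the infinite cylinder $Z=\{r<L\}$, whose boundary stays away from the axis. For a parameter $z=(z_0,z_1,z_2)$ with $|z|\le2\theta$, let
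$$f_z=T^3+z_2T^2+z_1T+z_0,\qquad T(\zeta)=L\tanh(\zeta/L),$$
and
$$w_z(r,y)=\frac12\int_{-1}^1f_z(y+itr)\,dt.$$
The function $f_z$ is holomorphic and bounded in the strip $|\operatorname{Im}\zeta|<3L/2$. So $w_z$ is real, axially symmetric and harmonic in $\R^3\times\R$ for $r<3L/2$, and all its derivatives are bounded for $r\le5L/4$. By \eqref{Defh} and \eqref{ThetaSmall}, for large $L$ we have
\begin{equation}\label{Propertieswz}
w_z=h_3+\sum_{m\le2}z_mh_m+O(L^{-2})\ \text{ in }B_1,\qquad|w_z(0,y)|\ge c\ \text{ for }|y|\ge\tfrac12.
\end{equation}
The constant $L$ is universal, and is fixed in Lemma \ref{Initial}.

\begin{defi}
The class $\cM(\delta,z)$ consists of the invariant minimizers $E$ in $Z$ such that $d_Z(E,0)\le C_0\delta$, and such that $E=\{\sigma<v(r,y)\}$ in $\{L/2\le r<L\}$, where
$$\|v\|_{C^{2,1/2}}\le C_0\delta,\qquad v(L,y)=\delta L^{-2}w_z(L,y).$$
\end{defi}

If $E_n\in\cM(\delta,z_n)$ and $z_n\to z$, then a subsequence converges in $L^1_{loc}$ to an element of $\cM(\delta,z)$.

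\begin{lem}
For a suitable $C_0=C_0(L)$ and all small $\delta$, each class $\cM(\delta,z)$ is non-empty.
\end{lem}

\begin{proof}
Let $E_*=\{\sigma<\delta\zeta(r)r^{-2}w_z\}$, where $\zeta$ is a cutoff supported in $(L/2,5L/4)$ and equal to $1$ near $L$. Then $E[-C\delta]\subset E_*\subset E[C\delta]$.

Minimize perimeter among sets that agree with $E_*$ outside $Z\cap\{|y|<k\}$. The solutions are closed under unions and limits, so there is a largest one, and it is invariant. Since $E[\pm C\delta]$ are minimizers in $\R^9$, we may intersect it with $E[C\delta]$ and add $E[-C\delta]$. This gives an invariant solution between these two sets. Let $k\to\infty$ along a subsequence, and call the limit $E$.

Since $Z$ is convex, the part of $\partial E$ in $\overline Z$ is a locally area-minimizing current. Its boundary is the smooth submanifold $\partial E_*\cap\partial Z$, with multiplicity one. As $\delta\to0$, these currents, as well as any translates of them in $y$, converge to $\bC\cap Z$. Their masses converge locally, and their boundaries converge smoothly. By Allard's boundary regularity theorem \cite{Al} and interior regularity, for small $\delta$ they are graphs over $\{L/4\le r\le L\}$, with small norm in some $C^{1,\gamma}$. The height of the graph is $O(\delta)$, so Schauder estimates give the bound on $v$.
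\end{proof}

\begin{lem}\label{Initial}
As $\delta\to0$, we have $d_{\{r<L/2\}}(E,\delta w_z)=o(\delta)$, uniformly in $z$ and in $E\in\cM(\delta,z)$. If $L$ is fixed large and $\delta$ is small, then each such $E$ is well-approximated, with
$$\delta/2\le a_3(E)\le2\delta,\qquad|\xi(E)-z|\le\theta/2.$$
\end{lem}

\begin{proof}
Take $\delta_n\to0$, $E_n\in\cM(\delta_n,z_n)$ and arbitrary $y_n\in\R$. Along a subsequence, $w_{z_n}(r,y+y_n)$ converges locally uniformly to some $\bar w$, and $(E_n-(0,y_n),\delta_n)\to r^{-2}w$ in $Z$. Both $w$ and $\bar w$ are bounded harmonic functions on a cylinder in $\R^3\times\R$. They have the same boundary values, by the bound on $v$. Hence $w=\bar w$, and Proposition \ref{Compactness} gives the first assertion. The second follows from \eqref{ModesConverge} and \eqref{Propertieswz}.
\end{proof}

For $E\in\cM(\delta,z)$, we write $E^i=E_{\rho_0^i}$ in this section and in the proof of Theorem \ref{MainExistence}. Define the \textit{exit index}
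$$j(E)=\inf\{i\ge0:E^i\notin\cS\}\in\{0,1,\dots,\infty\}.$$
Let $\delta$ be small. By Lemmas \ref{Dichotomy} and \ref{Initial}, for each finite $i\le j(E)$ the set $E^i$ is well-approximated, and
\begin{equation}\label{BeforeExit}
0<a_3(E^i)\le2\delta,\qquad d_{B_1}(E^i,0)\le Ca_3(E^i).
\end{equation}
If $j(E)$ is finite, then $|\xi(E^{j(E)})|>\theta$.

The next result is our substitute for uniqueness in the Plateau problem. The smallness of $\delta$ does not depend on $i$.

\begin{prop}\label{AlmostUnique}
If $\delta$ is small, then for all $z$, all $E,F\in\cM(\delta,z)$ and all finite $i\le\min\{j(E),j(F)\}$,
$$|\xi(E^i)-\xi(F^i)|\le\eps_0.$$
\end{prop}

\begin{proof}
Suppose that this fails for $\delta_n\to0$, $z_n$, $E_n$, $F_n$ and $i_n$. We pass to subsequences without comment. Set
$$\rho_n=\rho_0^{i_n},\qquad\eps_n=\max\{a_3(E_n^{i_n}),a_3(F_n^{i_n})\}.$$
Let $M_n$ and $N_n$ be the closures of $\partial E_n\cap Z$ and $\partial F_n\cap Z$. Define
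$$\Gamma_n=\sup_{X\in N_n}r^{5/2}\dist(X,M_n)<\infty.$$
The weight is chosen because
\begin{equation}\label{Supersolution}
\cL r^{-5/2}=-\tfrac14r^{-9/2}<0.
\end{equation}
We blow up at a point where the supremum is almost attained.

\smallskip
\textit{Step 1: a lower bound for $\Gamma_n$.} By \eqref{BeforeExit}, both $(E_n^{i_n},\eps_n)$ and $(F_n^{i_n},\eps_n)$ have limits in $B_1$. If these were equal, then by \eqref{ModesConverge} both quotients $a_3/\eps_n$ would tend to $1$, and $\xi(E_n^{i_n})-\xi(F_n^{i_n})$ would tend to $0$. So the limits differ at some point off the axis. This gives
\begin{equation}\label{GapLower}
\Gamma_n\ge c\,\eps_n\rho_n^{7/2},
\end{equation}
with $c>0$ independent of $n$.

Choose $X_n=(x_n,y_n)\in N_n$ where the weighted distance is at least $(1-\frac1n)\Gamma_n$. Let $r_n=|x_n|$ and $s_n=\min\{|X_n|,1\}$.

\smallskip
\textit{Step 2: if $|X_n|/\rho_n$ is bounded, then $r_n\ge c\rho_n$.} Suppose instead that $r_n/\rho_n\to0$. For each fixed $R$, both sets satisfy
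$$d_{B_{R\rho_n}\cap Z}(\,\cdot\,,0)\le C_R\lambda^3,\qquad\lambda^3:=\eps_n\rho_n^3.$$
If $i_n\to\infty$, this follows from \eqref{BeforeExit} at a fixed number of earlier scales, where $a_3$ is comparable by Lemma \ref{Dichotomy}. If $i_n$ is bounded, it follows from the definition of $\cM$. By \eqref{LambdaBounds}, there are then points of $E_n$ and of its complement within distance $C\lambda^3\max\{r_n,\lambda\}^{-2}$ of $X_n$. Hence $\Gamma_n\le C\eps_n\rho_n^3r_n^{1/2}$, which contradicts \eqref{GapLower}.

\smallskip
\textit{Step 3: the blow-up.} We claim that there are scales $\ell_n\sim r_n$ and a number $a$ such that $\ell_n^{-1}(E_n-(0,y_n))$ and $\ell_n^{-1}(F_n-(0,y_n))$ both converge to $E[a]$. If $a=0$, then we may take $\ell_n=r_n$, and the limit of the rescaled cylinders $Z$ may have a boundary. If $a\ne0$, then $\ell_n\to0$.

Suppose first that $r_n\ge cs_n$. By Step 2 we also have $r_n\ge c\rho_n$. The claim holds with $a=0$, by \eqref{BeforeExit} and the bound $d_Z(\cdot,0)\le C_0\delta_n$.

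Suppose now that $r_n/s_n\to0$. Then $|y_n|/\rho_n\to\infty$ by Step 2. If $|y_n|\ge1/2$, we apply Lemma \ref{Initial} around $(0,y_n)$. If $|y_n|<1/2$, we choose $i$ with $\rho_0/2\le\rho_0^{-i}|y_n|<1/2$. Then $i<i_n$, so $E_n^i,F_n^i\in\cS$. We apply Proposition \ref{Compactness} to each of these sets, normalized by its own $a_3$. In both cases the limit $w$ does not vanish at the relevant point of the axis, by \eqref{Propertieswz} in the first case, and by \eqref{LimitInS} and \eqref{ThetaSmall} in the second.

So Lemma \ref{Necks} provides scales $\lambda_n,\lambda_n'=o(s_n)$ and numbers $k,k'\neq0$ with the following property. For
$$\ell_n=\max\{r_n,\lambda_n,\lambda_n'\},$$
the two rescaled sets converge to $E[a]$ and $E[a']$, where
$$a=k\lim(\lambda_n/\ell_n)^3,\qquad a'=k'\lim(\lambda_n'/\ell_n)^3.$$
In particular $\dist(X_n,M_n)\le C\ell_n$, so $\Gamma_n\le C\ell_n^{7/2}$. Passing to the limit, $r^{5/2}\dist(\cdot,H_a)$ is bounded on $H_{a'}$. By \eqref{LeafGraph}, this forces $a=a'$.

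If $a=0$, then $\ell_n=r_n$ for large $n$. If $a\ne0$, then the rescaled points $X_n$ converge to a point of $H_a\times\R$, so $r_n\sim\ell_n$. The claim is proved.

\smallskip
\textit{Step 4: the case $a=0$.} After rescaling, near $(r,y)=(1,0)$ both surfaces have the form $\{\sigma=v(r,y)\}$, with functions $v_n,v_n'$ that tend to $0$ in $C^{2,1/2}$. This holds up to the boundary $\{r=L/r_n\}$ if the boundary comes near, and there $v_n=v_n'$. The distance from a point of the second surface to the first is $(1+o(1))|v_n'-v_n|$.

The difference $v_n'-v_n$ solves a linear elliptic equation whose coefficients converge to those of $\cL$. By interior and boundary estimates, $r_n^{7/2}(v_n'-v_n)/\Gamma_n$ converges in $C^1$ to a function $v$ with
$$\cL v=0,\qquad|v|\le r^{-5/2},\qquad|v(1,0)|=1,$$
and $v=0$ on the boundary, if there is one. So $(1,0)$ is an interior point, at which $r^{-5/2}$ touches $v$ or $-v$ from above. This contradicts \eqref{Supersolution}.

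\smallskip
\textit{Step 5: the case $a\neq0$.} Now both rescaled surfaces converge smoothly to $H_a\times\R$ on compact sets. Write the second as a normal graph over the first, and divide the graph function by $\Gamma_n\ell_n^{-7/2}$. In the limit we obtain a Jacobi field $v\not\equiv0$ on $H_a\times\R$ with $|v|\le r^{-5/2}$.

Let $v_0\sim r^{-2}$ be the positive Jacobi field given by dilations of $H_a$. Then $v/v_0\to0$ as $r\to\infty$, uniformly in $y$. After changing the sign of $v$ and passing to a limit of translates in $y$, we may assume that $v/v_0$ attains a positive maximum. By the strong maximum principle it is constant, which contradicts its decay.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Convergence rate to the tangent cone}

We first prove Theorem \ref{MainRates}, which will also give the precise asymptotics of the example. We need some facts about rotations. Let $G_0=G\times\{y\mapsto\pm y\}$ be the stabilizer of $E[0]$ in $O(9)$. It preserves $\Lambda$.

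\begin{lem}\label{Rotations}
Let $d_{B_1}(F,0)\le\delta$ and $R\in O(9)$.

1) $d_{B_1}(RF,0)\le\delta+C|R-I|$.

2) If $d_{B_1}(RF,0)\le\delta$, then $\dist(R,G_0)\le C\delta$.

3) If $|R-I|\le\delta$ and $\delta$ is small, then $|a_3(RF)-a_3(F)|\le C\delta^2$.
\end{lem}

\begin{proof}
The first statement holds because $\Lambda$ is Lipschitz in $B_1$.

By \eqref{LambdaBounds}, the set $\{|\Lambda|\le\delta\}\cap B_1$ has measure at most $C\delta$. So in 2), the sets $E[0]$ and $RE[0]$ are $C\delta$-close in $L^1(B_1)$. On the compact manifold $O(9)/G_0$ this distance is comparable to the Riemannian one, since $\nu\cdot\sB X$ vanishes on $\bC$ only if $\sB$ is tangent to $G_0$.

For 3), write $R=e^{\sB}$ with $|\sB|\le C\delta$. Then
$$a_3(RF)-a_3(F)=\int_0^1\int_{e^{t\sB}F}\nabla g_3\cdot\sB X\,dX\,dt.$$
The inner integral vanishes when the set is $E[0]$, because $E[0]$ and $g_3$ are invariant, and the average of $\sB$ under conjugation by $G$ is zero. Hence it is at most $C\delta\int_{\{|\Lambda|\le C\delta\}\cap B_1}r^{-3}\le C\delta^2$.
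\end{proof}

\begin{proof}[Proof of Theorem \ref{MainRates}]
By \cite[Theorem 1.1]{Sz1} and \cite[Theorem 1]{FTW}, $\bC$ is the only tangent cone of $E$ at $0$. After rescaling, and possibly taking the complement, $E$ is a minimizer in $B_2$ and $d_{B_1}(E_\rho,0)\to0$. In this proof, let
$$F^j=E_{2^{-j}},\qquad d_j=\min_{R\in O(9)}d_{B_1}(RF^j,0).$$
Then $d_j\to0$ and $d_{j+1}\le8d_j$. If some $d_j$ is zero, then a) holds, so we assume that $d_j>0$. By Lemma \ref{Rotations}, we can choose minimizing $R_j$ inductively so that
\begin{equation}\label{RotationSteps}
|R_{j+1}-R_j|\le Cd_j.
\end{equation}
By Lemma \ref{Jacobi}, we can fix $\alpha>0$ such that $1$ is the only degree of a homogeneous admissible Jacobi field in $[1-\alpha,1+\alpha]$. We call an index $j$ \textit{balanced} if
$$d_i\le2^{\alpha|i-j|}d_j\quad\text{for all }i\ge0.$$

\smallskip
\textit{Step 1: limits along balanced indices.} Let $j\to\infty$ along balanced indices. By \eqref{RotationSteps} and Lemma \ref{Rotations},
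$$d_{B_1}(R_jF^i,0)\le C2^{\alpha|i-j|}d_j.$$
So a subsequence of $(R_jF^j,d_j)$ converges in $\R^9$ to an admissible Jacobi field $u$, with
$$\sup_{\bC\cap B_\rho}r^2|u|\le C\max\{\rho^{3+\alpha},\rho^{3-\alpha}\}\quad\text{for all }\rho>0.$$
By Lemma \ref{Jacobi}, $u$ is $1$-homogeneous, and so
\begin{equation}\label{BalancedLimit}
u=c\phi+\nu\cdot\sB X,\qquad|c|+|\sB|\le C.
\end{equation}
A further rotation by $e^{d_j\sB'}$ adds $\nu\cdot\sB'X$ to the limit, as one sees from the graphs.

Let $i\in\{j-1,j,j+1\}$. Removing the second term of \eqref{BalancedLimit} by a rotation, we get $\limsup d_i/d_j\le\sup_{B_1}|ch_3|=|c|$. On the other hand, $R_i=R_j+O(d_j)$. So any limit of $(R_iF^i,d_j)$ has the form \eqref{BalancedLimit} with the same $c$, and $r^2$ times this limit equals $c$ at the point $(0,1)$. This gives $\liminf d_i/d_j\ge|c|$. Taking $i=j$ first, we conclude that
\begin{equation}\label{Ratios}
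|c|=1,\qquad d_{j\pm1}/d_j\to1.
\end{equation}

\smallskip
\textit{Step 2: the two alternatives.} Given $J$, let $j(J)$ be an index that maximizes $i\mapsto2^{-\alpha|i-J|}d_i$. It is balanced, by the triangle inequality. If $j(J)\ne J$, then its neighbor $i$ in the direction of $J$ satisfies $d_i\le2^{-\alpha}d_{j(J)}$. By \eqref{Ratios}, this is impossible when $j(J)$ is large. So there is $j_0$ such that, for every $J$, either $j(J)=J$ or $j(J)\le j_0$.

Suppose that $j(J)\le j_0$ for infinitely many $J$. For these $J$ and all $i\le J$, the maximality gives $d_i\le C2^{-\alpha i}$. So this bound holds for all $i$. By \eqref{RotationSteps}, $R_j$ converges at the same rate. Its limit lies in $G_0$, since $F^j\to E[0]$. This gives a).

In the remaining case, every large $j$ is balanced.

\smallskip
\textit{Step 3: the logarithmic law.} Let $e_j=a_3(R_jF^j)$. The field $\nu\cdot\sB X$ has zero average under $G$, so $|e_j|/d_j\to1$ by \eqref{ModesConverge} and Step 1. Also, the limit in \eqref{BalancedLimit} satisfies $r^2u=cy^3$ on the axis. By Lemma \ref{Drift},
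\begin{equation}\label{Decrement}
e_j-a_3(R_jF^{j+1})=(\beta\log2+o(1))\,|e_j|^{1/3}e_j.
\end{equation}
By Lemma \ref{Rotations}, $a_3(R_jF^{j+1})=e_{j+1}+O(d_j^2)$. Hence $e_j$ has a fixed sign for large $j$, and
$$|e_{j+1}|^{-1/3}-|e_j|^{-1/3}\to\tfrac13\beta\log2.$$
It follows that
$$|e_j|=(1+o(1))\Big(\frac{A}{j\log2}\Big)^3.$$
By \eqref{RotationSteps}, $R_j=R_\infty+O(j^{-2})$ for some $R_\infty\in G_0$. Replacing $R_j$ by $R_\infty^{-1}R_j$, and reflecting $E$ in $y$ if necessary, we may assume that $R_\infty=I$ and $e_j>0$.

By Step 1 and Proposition \ref{Compactness},
$$\min_{|\sB|\le C}d_{B_1}\big(e^{-d_j\sB}R_jF^j,\ e_jh_3\big)=o(d_j).$$
Since $h_3$ is $3$-homogeneous, this gives b), using the minimizing rotation for all $\rho\in(2^{-j-1},2^{-j}]$.

\smallskip
\textit{Step 4: consequences of b).} Suppose that there are singular points tending to $0$. Rescale them to the sphere $\partial B_{1/2}$ and apply the rotations above. The resulting sets, normalized by $\delta=(A/|\log\rho|)^3$, converge to $\phi$. By Lemma \ref{Graph}, the singular points satisfy $r\le C\delta^{1/3}$. By Lemma \ref{Necks}, at scale $\delta^{1/3}$ the surfaces converge smoothly to $H_{\pm1/8}\times\R$ near these points. This is a contradiction, so the singularity is isolated.

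The same description shows that $(0,1/2)$ is at distance at least $c\delta^{1/3}$ from $\partial(R_\rho E_\rho)$. Conversely, the bound $d_{B_1}(R_\rho E_\rho,0)\le C\delta$ and \eqref{LambdaBounds} bound the Hausdorff distance by $C\delta^{1/3}$. The rotation moves points by $O(\delta^{2/3})$. This proves the first part of \eqref{Slow}.

Finally, let $F=R_jF^j$, with outer normal $\nu_F$. The divergence theorem gives
$$\rho\frac{d}{d\rho}a_3(F_\rho)=-\int_{\partial F_\rho}g_3\,X\cdot\nu_{F_\rho}\,d\cH^8.$$
By the density estimates, $\cH^8(\partial F\cap B_{1/2}\cap\{r<t\})\le Ct^7$, so $\int_{\partial F\cap B_{1/2}}r^{-4}\le C$. The Cauchy--Schwarz inequality and the monotonicity formula now give
$$|a_3(F)-a_3(F_{1/2})|^2\le C\int_{\partial F\cap(B_{1/2}\setminus B_{1/8})}|X\cdot\nu_F|^2\le C\big(W(2^{-j-1})-W(2^{-j-3})\big).$$
By \eqref{Decrement}, the left-hand side is at least $cj^{-8}$. Summing over $j$, and using $W(0+)=0$, we obtain the second part of \eqref{Slow}.
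\end{proof}

\begin{rem}\label{InvariantCase}
If $E$ is invariant and $d_{B_1}(E_\rho,0)\to0$, then the same proof applies with $R_j=I$ and $d_j=d_{B_1}(F^j,0)$. The limit in \eqref{BalancedLimit} is invariant, so it has no second term. Thus b) holds with $R_\rho=I$ whenever a) fails.
\end{rem}

\begin{proof}[Proof of Theorem \ref{MainExistence}]
Fix $\delta$ small enough for the results of Section 4. We claim that $j(E)=\infty$ for some $z$ and some $E\in\cM(\delta,z)$. Suppose, on the contrary, that all exit indices are finite, and define
$$\Xi(E)=\xi(E^{j(E)}),\qquad\text{so that }|\Xi(E)|>\theta.$$

\smallskip
\textit{Step 1.} Let $E$ and $F$ belong to classes $\cM(\delta,\cdot)$, possibly with different parameters. We show that
\begin{equation}\label{Acute}
|\xi(E^i)-\xi(F^i)|\le2\eps_0\ \text{ for }i=\min\{j(E),j(F)\}\quad\Longrightarrow\quad\Xi(E)\cdot\Xi(F)>0.
\end{equation}
By symmetry we may assume that $i=j(E)$. If $j(F)=i$, the conclusion holds since $2\eps_0<\theta$. Otherwise $F^i\in\cS$, and Lemma \ref{Dichotomy} with \eqref{EpsChoice} gives
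$$|\xi(F^{i+1})-D\,\Xi(E)|\le(2\rho_0^{-3}+1)\eps_0\le\theta.$$
The eigenvalues of $D$ are at least $4$, so $\xi(F^{i+1})\cdot\Xi(E)\ge3|\Xi(E)|^2$. In particular $|\xi(F^{i+1})|>\theta$. Hence $j(F)=i+1$, and \eqref{Acute} follows.

\smallskip
\textit{Step 2.} For each $z$ choose one $E(z)\in\cM(\delta,z)$, and let $\Xi_z=\Xi(E(z))$. We show that each $z$ has a neighborhood in which $\Xi_{z'}\cdot\Xi_z>0$.

Let $z_n\to z$. Along a subsequence, $E(z_n)$ converges to some $F\in\cM(\delta,z)$. For each $i\le j(F)$ we have $a_3(F^i)>0$, so $\xi(E(z_n)^i)\to\xi(F^i)$. Since $|\Xi(F)|>\theta$, it follows that $j(E(z_n))\le j(F)$ for large $n$. Thus the index $i=\min\{j(E(z_n)),j(E(z))\}$ is at most $j(F)$. Proposition \ref{AlmostUnique}, applied to $F$ and $E(z)$, gives
$$|\xi(E(z_n)^i)-\xi(E(z)^i)|\le2\eps_0$$
for large $n$. So $\Xi_{z_n}\cdot\Xi_z>0$ by \eqref{Acute}, which proves the assertion.

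\smallskip
\textit{Step 3.} Cover the ball $\{|z|\le2\theta\}$ by finitely many such neighborhoods, of points $z^1,\dots,z^N$. Let $\{\zeta_k\}$ be a subordinate partition of unity, and define
$$V(z)=\sum_k\zeta_k(z)\,\Xi_{z^k}.$$
This vector field is continuous, and $V(z)\cdot\Xi_z>0$ for all $z$. In particular, it never vanishes.

If $|z|=2\theta$, then Lemma \ref{Initial} gives $j(E(z))=0$ and $z\cdot\Xi_z>0$. So $V(z)$ is not a negative multiple of $z$. But then the map $z\mapsto-2\theta V(z)/|V(z)|$ of the ball to itself has no fixed point, which contradicts Brouwer's theorem. The claim is proved.

\smallskip
\textit{Step 4.} Let $E$ be a minimizer with $j(E)=\infty$. By Lemma \ref{Dichotomy},
$$a_3(E^i)-a_3(E^{i+1})\sim a_3(E^i)^{4/3}\quad\text{for all }i,$$
so that $a_3(E^i)\sim i^{-3}$ for large $i$. By \eqref{BeforeExit}, $d_{B_1}(E_\rho,0)\to0$, and $\bC$ is the tangent cone of $E$ at $0$. Since $a_3(E^i)\le Cd_{B_1}(E^i,0)$, alternative a) of Theorem \ref{MainRates} fails.

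By Remark \ref{InvariantCase}, alternative b) holds with $R_\rho=I$. No reflection is needed, because $a_3(E^i)>0$. So \eqref{LogLaw} and \eqref{Slow} hold, and the origin is an isolated singular point. A fixed rescaling of $E$ is smooth in $B_1\setminus\{0\}$ and has the same asymptotics.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
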